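# Discriminant complements that are not aspherical: plane curves, projective hypersurfaces and plane curve singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moduli orbifold of smooth plane quartics is aspherical. We prove that the moduli orbifold of smooth plane curves of degree $d$ is not aspherical for any $d\ge7$: one of its higher homotopy groups has infinite rank. More generally, among all moduli orbifolds of smooth hypersurfaces of degree $d\ge 3$ in $\mathbb P^n$, $n\ge2$, at most fourteen are aspherical. The same method gives a negative answer to the $K(\pi,1)$ problem for discriminant complements of isolated hypersurface singularities. A counterexample is $y^3+x^9+ax^6y$ for small $a\neq0$.

## 1. Introduction

Let $\mathcal U_{n,d}$ be the space of smooth complex hypersurfaces of degree $d\geq 3$ in $\mathbb P^n$, and let $\mathcal M_{n,d}=[\mathcal U_{n,d}/\mathrm{PGL}_{n+1}]$ be the moduli orbifold. Its homotopy groups are by definition those of the homotopy quotient. For plane curves we write
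$$\mathcal U_d=\mathcal U_{2,d},\qquad N_d=\dim\mathcal M_{2,d}=\tbinom{d+2}{2}-9,$$
and $\rho_d:\pi_1(\mathcal U_d)\to\mathrm{Mod}(\Sigma_g)$ denotes the monodromy.

The local analogue of $\mathcal U_{n,d}$ is the *discriminant complement* $\Omega(f)$ of an isolated hypersurface singularity $f$. It is the set of parameters with smooth fibre in a small ball in the base of the miniversal deformation. Every versal deformation gives the same homotopy type.

For binary forms and for functions of one variable, these spaces are configuration spaces of points. A basic question is whether $\mathcal M_{n,d}$ and $\Omega(f)$ remain aspherical in more variables.

### Previous results

*Projective hypersurfaces.* The study of $\pi_1(\mathcal U_d)$ was proposed by Dolgachev and Libgober [DL], and Lönne [Lö1] found a presentation. Salter [Sa], extending work of Carlson and Toledo [CT], proved that $\ker\rho_d$ contains nonabelian free groups for all $d\ge4$.

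Higher homotopy groups have been understood only in small cases. The moduli orbifolds of plane cubics, of cubic surfaces [ACT] and of plane quartics [Ha] are aspherical. For quartics, Harris [Ha] showed that the locus of plane curves in Teichmüller space is homotopy equivalent to a wedge of circles. He deduced that $\ker\rho_4\cong F_\infty\times\mathbb Z/3$ and that $\pi_k(\mathcal U_4)\cong\pi_k(\mathrm{PGL}_3)$ for $k\ge2$. He identified the unknown topology of this locus as the obstacle in higher degree.

*Singularities.* For simple (ADE) singularities, $\Omega(f)$ is a $K(\pi,1)$ for an Artin group, by Brieskorn [Br] and Deligne [De]. Whether discriminant complements are always aspherical is a long-standing problem; see [Loo, p. 185] and [CHQY, §1]. Knörrer [Kn] gave a counterexample that is a zero-dimensional complete intersection. Chen, Huang, Qiu and Yu [CHQY] recently showed that the space curve singularities $T_7,W_8,Z_9,Z_{10}$ are counterexamples. None of these is a hypersurface, and to my knowledge the hypersurface case has remained open.

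*Conditional results.* Assuming a CAT(0) conjecture on finite Coxeter arrangements, Allcock [Al] proved asphericity for all unimodal hypersurface singularities. Under the same assumption he proved it for moduli of amply lattice-polarized K3 surfaces, which covers plane sextics by way of double planes.

### New results

**Theorem A.** *Let $d\ge7$. Then $\pi_1(\mathcal U_d)$ contains a free abelian subgroup of rank*
$$N_d+\max\{1,\lfloor (d-6)^2/4\rfloor\}$$
*on which $\rho_d$ is injective. There is an integer $k$ with $2\le k\le N_d$ such that*
$$\dim_{\mathbb Q}\pi_k(\mathcal M_{2,d})\otimes\mathbb Q=\dim_{\mathbb Q}\pi_k(\mathcal U_d)\otimes\mathbb Q=\infty .$$
*In particular, neither $\mathcal M_{2,d}$ nor any component of the locus of plane curves in Teichmüller space is aspherical.*

**Theorem B.** *For each of the following plane curve singularities $f$, the space $\pi_k(\Omega(f))\otimes\mathbb Q$ is infinite-dimensional for some $k\ge2$. In particular $\Omega(f)$ is not a $K(\pi,1)$.*

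1. *The bimodal singularity $f=y^3+x^9+ax^6y+bx^7y$, for every sufficiently small $a\ne0$ and every $b$. Here $\Omega(f)$ has the homotopy type of a complex of dimension at most $14$, while its fundamental group contains $\mathbb Z^{15}$.*
2. *Suitable ordinary $d$-fold points, for every $d\ge6$.*

Adding squares of new variables does not change the discriminant, so there are counterexamples in every number of variables $\ge2$.

**Theorem C.** *Let $n\ge2$ and $d\ge3$. The orbifold $\mathcal M_{n,d}$ is not aspherical, except possibly in the fourteen cases*
$$n=2,\ d\le6;\qquad n=3,\ d\le7;\qquad n=4,\ d\le4;\qquad n\in\{5,6,7\},\ d=3.$$

Three of these fourteen orbifolds are known to be aspherical. We do not decide the other eleven, which include plane quintics and sextics. If Allcock's conjecture holds, then Theorem A fails for $d=6$, and modality two is the least possible in Theorem B.

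### Method

A Stein manifold of complex dimension $N$ has the homotopy type of an $N$-dimensional complex (Andreotti–Frankel). It therefore cannot be aspherical if its fundamental group contains $\mathbb Z^{N+1}$. This obstruction is familiar from generic hyperplane arrangements [Hat].

We obtain large abelian subgroups from curves and hypersurfaces whose total Milnor number exceeds the number of available parameters. The singular points of such a curve cannot be deformed independently. The main observation is that their local fundamental groups nevertheless lift to mutually commuting subgroups.

## 2. Two topological lemmas

**Lemma 2.1.** *Let $Y$ be connected and homotopy equivalent to a CW complex of dimension at most $N$. If $\pi_1(Y)$ contains $\mathbb Z^r$ with $r>N$, then $\pi_k(Y)\otimes\mathbb Q$ is infinite-dimensional for some $2\le k\le N$.*

*Proof.* Passing to a cover, assume $\pi_1(Y)=\mathbb Z^r$. Suppose the conclusion fails. By Serre's theory, the homology $H_k(\widetilde Y;\mathbb C)$ of the universal cover is finite-dimensional for $k\le N$. It vanishes for $k>N$.

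Let $H=H_q(\widetilde Y;\mathbb C)$ be the top nonzero group. The action of $\mathbb Z^r$ on $H$ has a common eigenvector, so there is a character $\chi$ with
$$H_r(\mathbb Z^r;H\otimes\chi)\cong(H\otimes\chi)^{\mathbb Z^r}\ne0.$$
This is the corner term $E^2_{r,q}$ of the spectral sequence of the covering, so it survives. Thus $H_{r+q}(Y;\chi)\ne0$, which is impossible since $r+q>N$. ∎

The *local complement* of a hypersurface germ is its complement in a sufficiently small ball. By the conic structure theorem, shrinking the ball further is a homotopy equivalence. The next lemma is a local relative of the Oka–Sakamoto product theorem [OS], proved by Zariski's pencil method.

**Lemma 2.2.** *For $1\le i\le k$, let $\phi_i:(\mathbb C^N,0)\to(\mathbb C^{\mu_i},0)$ be a holomorphic submersion germ, and let $\Delta_i=\{h_i=0\}$ be a hypersurface germ in its target. Let $G_i$ and $G$ be the fundamental groups of the local complements of $\Delta_i$ and of $D=\bigcup_i\phi_i^{-1}(\Delta_i)$. Assume:*

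$(*)$ *For every $i$, the restriction of $H_i=\prod_{j\ne i}h_j\circ\phi_j$ to $Z_i=\phi_i^{-1}(0)$ is nonzero and squarefree.*

*Then the homomorphism $(\phi_{1*},\dots,\phi_{k*}):G\to G_1\times\dots\times G_k$ has a section.*

We do not assume that $(\phi_1,\dots,\phi_k)$ is a submersion. In particular, $\sum\mu_i$ may exceed $N$.

*Proof.* The case $k=1$ is clear, so let $k\ge2$. It suffices to find normal subgroups $K_i\lhd G$ such that $\phi_{i*}:K_i\to G_i$ is an isomorphism and $\phi_{j*}(K_i)=1$ for $j\ne i$. Indeed, then $[K_i,K_j]\subset K_i\cap K_j=1$, and the inverses of these isomorphisms multiply to give a section.

Fix $i$. Choose coordinates $(u,v,t)$, with $t\in\mathbb C$, such that $\phi_i=u$ and $H_i(0,0,t)\not\equiv0$. By Weierstrass preparation there is an arbitrarily small neighbourhood
$$W=W_u\times W_v\times\{|t|<2\varepsilon\},$$
with $W_u$ and $W_v$ balls, on which $H_i$ is a unit times a monic polynomial $P(u,v,t)$ in $t$ whose roots all satisfy $|t|<\varepsilon$. The map $\pi_1(W\setminus D)\to G$ is onto, because $W$ contains a smaller ball.

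By $(*)$, there is $v_0\in W_v$ such that $P(0,v_0,t)$ has simple roots. The same holds for $P(u,v_0,t)$ when $u$ lies in a smaller ball $W_u'$ about $0$. Over $W_u'\times\{v_0\}$, the complement of $\{P=0\}$ is therefore a trivial bundle whose fibre $R$ is a disc with finitely many punctures. Choose a trivialization in which the section $t=\varepsilon$ is constant. It gives a map $(W_u'\setminus\Delta_i)\times R\to W\setminus D$, and hence a homomorphism
$$\iota:G_i\times\pi_1(R)\longrightarrow G.$$

We claim that $\iota$ is onto. Put $Y=(W_u\setminus\Delta_i)\times W_v$. Let $Y^\circ\subset Y$ be the set over which $P$ has simple roots, and let $E^\circ$ be the part of $W\setminus D$ over $Y^\circ$. The complement of $E^\circ$ in $W\setminus D$ is a proper analytic subset, so $\pi_1(E^\circ)\to\pi_1(W\setminus D)$ is onto. Moreover $E^\circ\to Y^\circ$ is a fibre bundle with fibre $R$ and section $t=\varepsilon$. Thus $\pi_1(E^\circ)$ is generated by loops in $R$ and loops in the section. The section extends to a map $Y\to W\setminus D$, and every loop in $Y$ can be deformed into $(W'_u\setminus\Delta_i)\times\{v_0\}$. This proves the claim.

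It follows that $K_i=\iota(G_i\times1)$ is normal in $G$. Since $\phi_i=u$, the map $\phi_{i*}$ takes $K_i$ isomorphically to $G_i$. Finally, $K_i$ is represented by loops in the ball $W'_u\times\{(v_0,\varepsilon)\}$, on which $H_i$ has no zeros. Hence $\phi_{j*}(K_i)=1$ for $j\ne i$. ∎

## 3. Abelian subgroups from singular curves

We use standard facts about simple singularities and versal deformations from [AGV, Loo].

To a simple curve singularity of type $A_k$, $D_k$, $E_6$, $E_7$, $E_8$, attach the integer
$$e=k+1,\quad k-1,\quad 4,\quad 5,\quad 5,$$
respectively. Give the weighted homogeneous normal form degree $1$, and let $\mathfrak m$ be the maximal ideal. Then every element of $\mathfrak m^e$ has weighted order at least $1$. Consequently $\mathfrak m^e$ lies in the Jacobian ideal, and a small perturbation by elements of $\mathfrak m^e$ does not change the Milnor number.

Let $F\in\mathbb C[x,y]$ define a reduced curve whose singular points $p_1,\dots,p_k$ are all simple. Write $\mu_i$ and $e_i$ for their invariants, and put $\mu(F)=\sum\mu_i$. Let $L$ be a finite-dimensional vector space of polynomials. Call $(F,L)$ *admissible* if, for every $i$:

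* **(a)** $L$ maps onto $\mathcal O_{p_i}/(F,F_x,F_y)$.
* **(b)** There is a polynomial $Q_i\in\mathfrak m_{p_i}^{e_i}$ such that $Q_i(p_j)\neq0$ for $j\ne i$, and $Q_i,\,xQ_i,\,yQ_i\in L$.

Write $\mathcal P_m$ for the space of polynomials of degree at most $m$. We have the following sufficient condition:
$$\text{if } L\supset\mathcal P_{e+1}\text{ with }e=\max_i e_i,\text{ then }(F,L)\text{ is admissible.}\tag{3.1}$$
Indeed, (a) is then clear, and for (b) we take $Q_i$ to be the $e_i$-th power of the equation of a general line through $p_i$.

Near $p_i$, the family $\{F+b=0\}_{b\in L}$ is induced from the miniversal deformation by a germ $\phi_i:(L,0)\to(\mathbb C^{\mu_i},0)$. Let $h_i$ be the reduced equation of the discriminant in $\mathbb C^{\mu_i}$.

**Lemma 3.1.** *If $(F,L)$ is admissible, then the $\phi_i$ and $h_i$ satisfy the hypotheses of Lemma 2.2.*

*Proof.* Condition (a) says that $\phi_i$ is a submersion. Fix $i$ and consider
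$$\Lambda=\{Q_i\cdot(t+\beta x+\gamma y):t,\beta,\gamma\in\mathbb C\}\subset L.$$
Small perturbations in $\Lambda$ retain a singular point of Milnor number $\mu_i$ at $p_i$. In the miniversal deformation of a simple singularity, only the central fibre has such a point. Hence $\Lambda\subset Z_i$ as germs. A repeated factor of $H_i|_{Z_i}$ would restrict to a repeated factor on $\Lambda$, so it suffices to show that $H_i|_\Lambda$ is nonzero and squarefree.

Let $j\ne i$, and let $u_0$ be the constant term in the miniversal deformation at $p_j$. The polynomial $h_j$ is weighted homogeneous and is monic of degree $\mu_j$ in $u_0$. The other parameters have smaller positive weights, so the lowest-order term of $h_j$ is $u_0^{\mu_j}$. Since $Q_i(p_j)\ne0$, the curve $t\mapsto\phi_j(tQ_i)$ has nonzero $u_0$-derivative at $0$. Thus $H_i$ vanishes to order exactly $m=\sum_{j\ne i}\mu_j$ on the $t$-axis of $\Lambda$.

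The curve $F+Q_i(t+\beta x+\gamma y)=0$ is singular near $p_j$ exactly when $-t$ is a critical value of $F/Q_i+\beta x+\gamma y$ near $p_j$. For general small $(\beta,\gamma)$, this function has $m$ nondegenerate critical points near the points $p_j$, $j\ne i$. The gradient of each critical value with respect to $(\beta,\gamma)$ is the corresponding critical point $(x,y)$. These gradients are distinct, so the $m$ critical values are distinct for general $(\beta,\gamma)$.

Therefore $H_i|_\Lambda$ is a unit times a Weierstrass polynomial of degree $m$ in $t$ with nonzero discriminant. ∎

We compactify the curves $\{F+b=0\}$, for small $b\in L$, in one of two ways. In both cases we call the result $C_b$.

* *Projective case.* Here $L\subset\mathcal P_{\deg F-1}$, the curve $F=0$ is transverse to the line at infinity, and $C_b$ is the projective closure.
* *Bounded case.* Here $C_b$ is the intersection with a fixed closed ball. The ball contains all the $p_i$ in its interior, and its boundary is transverse to $F=0$.

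For a surface $S$ with boundary, isotopies in $\mathrm{Mod}(S)$ are not required to fix the boundary pointwise.

**Proposition 3.2.** *Suppose that $(F,L)$ is admissible and that every connected component of $C_0\setminus\{p_1,\dots,p_k\}$ has negative Euler characteristic. Let $G$ be the fundamental group of the set of small $b\in L$ with $C_b$ smooth, and let $S$ be a smooth fibre. Then $G$ has a subgroup isomorphic to $\mathbb Z^{\mu(F)}$ on which the monodromy $G\to\mathrm{Mod}(S)$ is injective.*

*Proof.* Let $M_1,\dots,M_k\subset S$ be the disjoint Milnor fibres of the $p_i$. Away from the $p_i$, the family is smoothly trivial over a whole neighbourhood of $0\in L$. The monodromy therefore factors as
$$G\longrightarrow\prod_iG_i\longrightarrow\mathrm{Mod}(S),$$
where $G_i$ acts by its geometric monodromy on $M_i$, extended by the identity. The first map has a section, by Lemmas 2.2 and 3.1. So it suffices to find the required subgroup in $\prod G_i$.

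We use the following classical facts [Br, PV, Ma].

* The group $G_i$ is the Artin group of the Dynkin diagram of $p_i$.
* Its standard generators act as Dehn twists about curves that intersect according to the diagram, and $M_i$ is a regular neighbourhood of their union.
* The subgroup generated by a connected subdiagram has a central element that acts as a product of positive powers of the twists about all boundary components of the corresponding regular neighbourhood.

Order the vertices of each diagram so that every initial segment is connected. We obtain nested regular neighbourhoods
$$M_i^1\subset M_i^2\subset\dots\subset M_i^{\mu_i}=M_i,$$
each in the interior of the next, and corresponding elements $z_i^1,\dots,z_i^{\mu_i}\in G_i$. These elements commute, since each is central in a subgroup containing the preceding ones.

The surface $M_i^1$ is an annulus. Since the diagram is a tree, $M_i^l$ arises from $M_i^{l-1}$ by attaching one band. So the region between their boundaries consists of one pair of pants and some annuli, each annulus joining $\partial M_i^{l-1}$ to $\partial M_i^l$. For $l\ge2$, let $c_i^l\subset\partial M_i^l$ be a boundary curve of this pair of pants. Let $c_i^1$ be a boundary curve of $M_i^1$.

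Cut $S$ along all the curves in all the $\partial M_i^l$. The pieces are the annuli and pairs of pants just described, together with the components of $S\setminus\bigcup M_i$. The latter have negative Euler characteristic by hypothesis. By additivity of the Euler characteristic, no cutting curve bounds a disc or is parallel to $\partial S$. For the same reason, two cutting curves are isotopic only if a chain of annular pieces joins them.

A chain of annuli starting at $c_i^l$ cannot leave $M_i$ and cannot reach a level below $l$. Hence
$$c_i^l\text{ is isotopic to a component of }\partial M_j^{l'}\text{ only if }j=i\text{ and }l'\ge l.$$

Now consider $\prod(z_i^l)^{n_{il}}$ with some nonzero exponent. Choose $i$ for which some $n_{il}\ne0$, and take the largest such $l$. The monodromy of this element is a multitwist, in which the exponent of the isotopy class of $c_i^l$ is a positive multiple of $n_{il}$. Twists about disjoint, pairwise nonisotopic, essential, nonperipheral curves freely generate an abelian group [FM, Chapter 3]. So the monodromy is nontrivial. ∎

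## 4. Plane curves: proof of Theorem A

### 4.1. Curves with large total Milnor number

We use a construction of Persson [Pe]. For $d\ge6$, write $d=2m+\ell$ with $m\ge2$ and $\ell\in\{2,3\}$. The smooth conic
$$q(X,Y,Z)=X^2+Y^2+Z^2-2XY-2YZ-2ZX=0$$
is tangent to the three coordinate lines and misses their intersection points. Let $\Gamma$ be the curve $q(x^m,y^m,z^m)=0$. Let $C^{(d)}$ be the union of $\Gamma$ with $\ell$ of the coordinate lines.

Away from the coordinate lines, $\Gamma$ is an unramified cover of the conic with three points removed. It meets $x=0$ in $m$ points. Since $q=(Y-Z)^2-X(2Y+2Z-X)$, the local equation of $\Gamma$ at each of them is $w^2=x^m$, of type $A_{m-1}$. Adding the line gives $x(w^2-x^m)=0$, of type $D_{m+2}$. The other coordinate lines behave in the same way, and the added lines meet each other in $\binom\ell2$ nodes. Thus
$$\mu(C^{(d)})=3m(m-1)+3\ell m+\tbinom\ell2 .$$
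Subtracting $N_d$ gives $(m-2)^2$ when $\ell=2$, and $(m-1)(m-2)$ when $\ell=3$. In both cases,
$$\mu(C^{(d)})=N_d+\lfloor(d-6)^2/4\rfloor.\tag{4.1}$$

Every singular point has $e\le m+1\le d-3$. Each component of the smooth locus is either a finite cover of a thrice-punctured sphere or a line with $m+\ell-1\ge3$ punctures. So each has negative Euler characteristic.

For $d=7$ we need a better curve, a maximizing septic in the sense of [DP]. Take the tricuspidal quartic parametrized by
$$x=2t+t^{-2},\qquad y=2t^{-1}+t^2,$$
whose cusps are at $t^3=1$, and add the three lines $x^3=y^3$. Since
$$x-y=-(t-1)^3(t+1)/t^2,$$
the line $x=y$ is a cuspidal tangent and meets the quartic transversally at one further point. The symmetry of order three gives the same description of the other two lines. The three lines meet at the origin, which is not on the quartic.

This septic has singularities $3E_7+D_4+3A_1$, so
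$$\mu=28=N_7+1.$$
All its singular points have $e\le5$. Its smooth locus consists of three spheres with three punctures and one sphere with six punctures.

### 4.2. Conclusion of the proof

Use the septic for $d=7$ and $C^{(d)}$ for $d\ge8$. Choose a general line at infinity, let $F$ be the affine equation, and take $L=\mathcal P_{d-1}$. The pair $(F,L)$ is admissible by (3.1). The projective case of Proposition 3.2 gives a subgroup $A\subset\pi_1(\mathcal U_d)$, free abelian of the stated rank $r>N_d$, on which $\rho_d$ is injective.

Let $\mathcal U'$ be a component of the finite cover of $\mathcal U_d$ that parametrizes curves with a basis of $H_1(-;\mathbb Z/3)$. Since $\mathcal U_d$ is affine, so is $\mathcal U'$. The group $\mathrm{PGL}_3$ acts freely on $\mathcal U'$, because an automorphism of a curve of genus at least two that is trivial on mod $3$ homology is the identity. By Luna's slice theorem,
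$$\mathcal U'\longrightarrow Y=\mathcal U'/\mathrm{PGL}_3$$
is a principal bundle over a smooth affine variety of dimension $N_d$.

The universal curve descends to $Y$, so the monodromy of $\pi_1(\mathcal U')$ factors through $\pi_1(Y)$. Hence $A\cap\pi_1(\mathcal U')\cong\mathbb Z^r$ injects into $\pi_1(Y)$. By Andreotti–Frankel and Lemma 2.1, $\pi_k(Y)\otimes\mathbb Q$ is infinite-dimensional for some $2\le k\le N_d$.

The variety $Y$ is an orbifold cover of $\mathcal M_{2,d}$. Each component of the planar locus in Teichmüller space is also a cover of $\mathcal M_{2,d}$, by [Ha, §4.1]. So all of these have the same higher homotopy groups. Finally, the homotopy groups of $\mathrm{PGL}_3$ are finitely generated. The exact sequence of $\mathcal U'\to Y$ therefore gives the assertion about $\pi_k(\mathcal U_d)$. ∎

## 5. Singularities: proof of Theorem B

We build an abelian subgroup at a special point of a $\mu$-constant stratum. We then move it to a general point of the stratum, where the discriminant complement has small homotopy dimension.

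Let $f_0\in\mathbb C[x,y]$ have an isolated singularity and be weighted homogeneous of degree $\delta$, with positive integer weights. Choose a monomial basis of its Jacobian algebra. Let $L_-$ be the span of the basis monomials of weighted degree less than $\delta$, and let $L_+$ be the span of the others. Put $c=\dim L_-$.

**Proposition 5.1.** *Suppose that some $F\in f_0+L_-$ satisfies the following conditions.*

* *The curve $F=0$ has only simple singularities, and $(F,L_-)$ is admissible.*
* *Every component of the smooth locus of this affine curve has negative Euler characteristic.*
* *$\mu(F)\ge c$.*

*Then for all small $s\in L_+$ outside a proper analytic subset, $\Omega(f_0+s)$ has the homotopy type of a complex of dimension at most $c$, and its fundamental group contains $\mathbb Z^{c+1}$.*

*Proof.* Represent the miniversal deformation $f_0+u+s$ in a Milnor ball, over a small polydisc
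$$B=B_-\times B_+\subset L_-\oplus L_+ .$$
Let $\Delta\subset B$ be the discriminant. The germs $f_0+s$ are semi-quasihomogeneous with the same Milnor number as $f_0$, so the origin is the only singular point of the fibre over $(0,s)$. By openness of versality, $\Omega(f_0+s)$ is homotopy equivalent to the local complement of $\Delta$ at $(0,s)$.

*Step 1: the dimension bound.* Choose a complex analytic Whitney stratification of $B$ in which $\Delta$ and $\{0\}\times B_+$ are unions of strata. For $s$ outside a proper analytic subset, $(0,s)$ lies in the stratum that is open in $\{0\}\times B_+$. By Thom–Mather local triviality, the pair $(B,\Delta)$ near $(0,s)$ is the product of this stratum with the transverse slice $B_-\times\{s\}$. So $\Omega(f_0+s)$ is homotopy equivalent to the complement of a hypersurface in a ball in $\mathbb C^c$. This is a Stein manifold of dimension $c$.

*Step 2: an abelian subgroup at $s=0$.* Let $\mathbb C^*$ act on $\mathbb C^2$ with the given weights, and on polynomials by
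$$(\lambda*g)(p)=\lambda^\delta g(\lambda^{-1}\cdot p).$$
This action fixes $f_0$. It has positive weights on $L_-$ and nonpositive weights on $L_+$. Its generating vector field is tangent to $\Delta$. Hence a path in $B$ that is contained in an orbit either lies in $\Delta$ or avoids $\Delta$.

Replace $F$ by $\lambda*F$ with $\lambda>0$ small. The hypotheses are preserved, and now $F\in f_0+B_-$. Moreover, the affine curve $F=0$ is obtained from its part in the Milnor ball by attaching collars. Identify $B_-$ with $B_-\times\{0\}$. The bounded case of Proposition 3.2 gives a subgroup
$$A\cong\mathbb Z^c\subset\pi_1(B_-\setminus\Delta)$$
on which the monodromy to $\mathrm{Mod}(S)$ is injective. Here $S$ is the Milnor fibre of $f_0$.

Let $z\in\pi_1(B_-\setminus\Delta)$ be the class of the orbit of the base point $u$ under the circle $|\lambda|=1$. It has three properties.

* It is central, being the class of an orbit of a circle action.
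* Its monodromy in $\mathrm{Mod}(S)$ is trivial, because the circle action lifts to the family of curves.
* A defining equation of $\Delta$ has positive winding number along $z$. Indeed, the orbit bounds the holomorphic disc $\lambda\mapsto\lambda*u$, $|\lambda|\le1$, which meets $\Delta$ at $\lambda=0$.

Both the monodromy and the winding number are defined on $\pi_1(B\setminus\Delta)$. It follows that $A\times\langle z\rangle\cong\mathbb Z^{c+1}$ injects into $\pi_1(B\setminus\Delta)$.

*Step 3: moving the subgroup to $(0,s)$.* Let $K$ be the $2$-skeleton of the $(c+1)$-torus. Realize the subgroup from Step 2 by a map $\kappa:K\to B_-\setminus\Delta$. By compactness, there is a smaller polydisc $B'_+\subset B_+$ such that $\kappa(K)\times B'_+$ avoids $\Delta$.

Let $s\in B'_+$, $u\in\kappa(K)$ and $0<\lambda\le1$. The path
$$\tau\longmapsto\bigl(\tau*u,\ (\tau/\lambda)*s\bigr),\qquad\lambda\le\tau\le1,$$
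lies in one orbit. By the signs of the weights, it stays in $B_-\times B'_+$. Its endpoint at $\tau=1$ lies in $\kappa(K)\times B_+'$, hence outside $\Delta$. Therefore its other endpoint $(\lambda*u,s)$ is also outside $\Delta$.

Thus the maps $(\kappa,0)$, $(\kappa,s)$ and $(\lambda*\kappa,s)$ are homotopic in $B\setminus\Delta$, and so all of them are injective on fundamental groups. As $\lambda\to0$, the image of the last map lies in arbitrarily small balls about $(0,s)$. Hence $\mathbb Z^{c+1}$ injects into the fundamental group of the local complement at $(0,s)$. ∎

**Proof of Theorem B(1).** Take $f_0=y^3+x^9$, where $x$ and $y$ have weights $1$ and $3$. Then
$$L_-=\langle1,x,\dots,x^7,\ y,xy,\dots,x^5y\rangle,\qquad L_+=\langle x^6y,\ x^7y\rangle,\qquad c=14.$$
We use Pham's deformation [Ph] of this singularity into $E_6+E_8$:
$$F=y^3+(x+5)^4(x-4)^5.$$
The coefficient of $x^8$ is zero, so $F\in f_0+L_-$. The singular points are an $E_6$ at $(-5,0)$ and an $E_8$ at $(4,0)$. Hence $\mu(F)=14=c$.

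The two local algebras in condition (a) are $\mathbb C[x,y]/(y^2,(x+5)^3)$ and $\mathbb C[x,y]/(y^2,(x-4)^4)$, and $L_-$ maps onto each. Condition (b) holds with $Q_1=(x+5)^4$ and $Q_2=(x-4)^5$. The smooth locus of $F=0$ is an unramified triple cover of $\mathbb C\setminus\{-5,4\}$, so the Euler characteristic condition holds.

Proposition 5.1 and Lemma 2.1 now prove the assertion for all small $(a,b)$ outside a proper analytic germ in $(\mathbb C^2,0)$. Such a germ has finitely many branches. So for every sufficiently small $a\ne0$, the assertion holds for some $b\ne0$. Rescaling $x$ and $y$ identifies all nonzero values of $b$ while fixing $a$. This settles every $b\ne0$.

For $b=0$, and only there, we use a theorem of Wirthmüller ([Wi]; see also [Da]). It states that the miniversal deformation of a non-simple weighted homogeneous isolated hypersurface singularity is topologically trivial along the parameter of the basis monomial of highest weighted degree. For $y^3+x^9+ax^6y$, that monomial is $x^7y$. So the discriminant complements for $b=0$ and for small $b\neq0$ are homotopy equivalent. ∎

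**Proof of Theorem B(2).** Let $d\ge6$, and let $F$ be an affine equation of the curve $C^{(d)}$ of §4.1 with respect to a general line at infinity. Its top-degree form $f_0$ is a product of $d$ distinct linear forms.

The space $L_-$ is the sum of $\mathcal P_{d-2}$ and a complement of $\langle\partial_xf_0,\partial_yf_0\rangle$ in the forms of degree $d-1$. So after translating the coordinates we have $F\in f_0+L_-$. Since every singular point has $e\le d-3$, the pair $(F,L_-)$ is admissible by (3.1). The Euler characteristic condition holds by §4.1, since removing the points at infinity only lowers Euler characteristics. Finally, by (4.1),
$$c=\tbinom{d+1}2-2=N_d-(d-6)\le\mu(F).$$
Proposition 5.1 and Lemma 2.1 apply, and the germs $f_0+s$ are ordinary $d$-fold points. ∎

*Remark.* For plane curve germs of multiplicity at most three, Lönne [Lö2] proved that $\pi_1(\Omega(f))$ is constant along the $\mu$-constant stratum. Step 3 of Proposition 5.1 does not require such constancy.

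## 6. Higher dimensions: proof of Theorem C

The case $n=2$ is contained in Theorem A. For $n\ge3$ we use the following criterion.

**Proposition 6.1.** *Let $d\ge3$, and suppose that some hypersurface of degree $d$ in $\mathbb P^n$ has exactly $\nu$ singular points, all of them nodes. If $\mathcal M_{n,d}$ is aspherical, then*
$$\nu\le b(n,d):=\tbinom{n+d}{n}-n(n+1).$$

*Proof.* Let $V$ be the affine variety of forms of degree $d$ that define smooth hypersurfaces. It has dimension $\binom{n+d}n$.

*Step 1: commuting loops.* Let $F$ be the nodal form. Choose an affine chart containing its nodes $p_1,\dots,p_\nu$. For a form $F'$ near $F$, let $\phi_i(F')$ be its critical value near $p_i$ in this chart. The discriminant near $F$ is $\{\prod\phi_i=0\}$, and the differential of $\phi_i$ at $F$ is evaluation at $p_i$.

Any three of these differentials are linearly independent. So on $\{\phi_i=0\}$, the other functions $\phi_j$ are reduced equations of distinct smooth hypersurfaces. Lemma 2.2 gives commuting local loops $t_1,\dots,t_\nu$ such that $\phi_j$ has winding number $\delta_{ij}$ along $t_i$. Let $A\subset\pi_1(V)$ be the abelian group they generate.

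*Step 2: $A$ maps onto $(\mathbb Z/p)^\nu$ for some prime $p$.* Following Carlson and Toledo [CT], consider the family of cyclic covers $X=\{w^d=F'\}\subset\mathbb P^{n+1}$ over $V$. Near $p_i$ it has the form
$$w^d=x_1^2+\dots+x_n^2+\phi_i .$$
Put $\zeta=e^{2\pi\sqrt{-1}/d}$. In the middle homology of this local Milnor fibre, the $\zeta$-eigenspace of the deck transformation $w\mapsto\zeta w$ is a line $\mathbb Cv_i$. The local monodromy $(x,w)\mapsto(-x,\zeta w)$ acts on this line by $\lambda=(-1)^n\zeta$. Since $d\ge3$, we have $\lambda\ne1$.

The radical of the intersection form of a Milnor fibre is the fixed space of its monodromy. So $v_i$ is not in the radical, and its image in $H_n(X;\mathbb C)$ is nonzero. The loop $t_i$ multiplies $v_i$ by $\lambda$ and fixes $v_j$ for $j\ne i$. Hence $A$ maps onto $\langle\lambda\rangle^\nu$. Take $p$ to be a prime dividing the order of $\lambda$.

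*Step 3: bounding the torsion.* Assume now that $\mathcal M_{n,d}$ is aspherical. Put $\mathrm{SL}=\mathrm{SL}_{n+1}(\mathbb C)$, and denote homotopy quotients by a subscript $h$. The maps
$$V_{h\mathrm{SL}}\longrightarrow(\mathcal U_{n,d})_{h\mathrm{SL}}\longrightarrow(\mathcal U_{n,d})_{h\mathrm{PGL}}$$
have aspherical homotopy fibres, namely $\mathbb C^*$ and $B(\mathbb Z/(n+1))$. So $V_{h\mathrm{SL}}$ is aspherical.

Since $\mathrm{SL}$ is simply connected, its action lifts to the universal cover $\widetilde V$ and commutes with the deck group. The space $\widetilde V_{h\mathrm{SL}}$ is the universal cover of $V_{h\mathrm{SL}}$, so it is contractible. Consequently
$$\widetilde V_{hH}\simeq\mathrm{SL}/H\quad\text{for every finite subgroup }H\subset\mathrm{SL}.$$
In particular, $\widetilde V\simeq\mathrm{SU}(n+1)$.

The action of $\mathrm{SL}$ on $V$ is proper with finite stabilizers, because smooth hypersurfaces are stable [MFK, Chapter 4, §2]. The same then holds on $\widetilde V$. In fact the action on $\widetilde V$ is free. If a nontrivial finite cyclic group $H$ fixed a point, then $BH$ would be a retract of $\widetilde V_{hH}\simeq\mathrm{SL}/H$. This is impossible, since $BH$ has nonzero homology in arbitrarily high degrees.

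Thus $T=\widetilde V/\mathrm{SL}$ is a contractible manifold on which $\pi_1(V)$ acts smoothly. By Smith's fixed point theorem, the finite $p$-group $E=\{a\in A:a^p=1\}$ fixes a point of $T$. So $E$ acts freely on a free $\mathrm{SL}$-orbit in $\widetilde V$, commuting with $\mathrm{SL}$. This embeds $E$ in $\mathrm{SL}$. A finite abelian subgroup of $\mathrm{SL}$ is diagonalizable, so $\dim_{\mathbb F_p}E\le n$.

Let $r$ be the rank of $A$. By Step 2,
$$\nu\le\dim_{\mathbb F_p}A/pA=r+\dim_{\mathbb F_p}E\le r+n .$$

*Step 4: the dimension count.* Choose a subgroup $\mathbb Z^r\subset A$. Up to homotopy, $\widetilde V/\mathbb Z^r$ fibres over the $r$-torus with fibre $\mathrm{SU}(n+1)$. It therefore has nonzero mod $2$ homology in degree $r+n(n+2)$. It also covers the affine variety $V$, so its homology vanishes above degree $\binom{n+d}n$. Hence
$$(\nu-n)+n(n+2)\le\tbinom{n+d}n ,$$
which is the required inequality. ∎

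It remains to exhibit hypersurfaces with more than $b(n,d)$ nodes. We use Chmutov's Chebyshev hypersurfaces (see [AGV, vol. II]).

The Chebyshev polynomial $T_d$ has $\alpha=\lfloor d/2\rfloor$ critical points with value $-1$ and $\beta=\lfloor(d-1)/2\rfloor$ critical points with value $1$, all nondegenerate. The projective closure of
$$T_d(x_1)+\dots+T_d(x_n)=n-2k$$
is smooth at infinity. Its singular points are $\binom nk\alpha^k\beta^{n-k}$ nodes. Put
$$\nu(n,d)=\max_k\tbinom nk\alpha^k\beta^{n-k},\qquad R(n,d)=\nu(n,d)\Big/\tbinom{n+d}n .$$
By Proposition 6.1, $\mathcal M_{n,d}$ is not aspherical when $R(n,d)>1$. The ratio $R$ has two monotonicity properties.

*First, $R(n,d+2)\ge R(n,d)$.* Replacing $d$ by $d+2$ increases $\alpha$ and $\beta$ by one, so it multiplies the numerator by at least $(1+2/d)^n$. It multiplies the denominator by the smaller factor $\prod_{i=1}^n\bigl(1+\frac2{d+i}\bigr)$.

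*Second, $R(n+1,d)\ge R(n,d)$ for $n\ge4$.* If $k$ attains the maximum for $(n,d)$, then
$$\frac{\nu(n+1,d)}{\nu(n,d)}\ \ge\ (n+1)\max\Bigl\{\frac\alpha{k+1},\frac\beta{n+1-k}\Bigr\}\ \ge\ \frac{(n+1)(d-1)}{n+2}.$$
The denominator of $R$ is multiplied by $(n+d+1)/(n+1)$. The required comparison is equivalent to $d(n^2+n-1)\ge(n+1)(2n+3)$, which holds for $d\ge3$ and $n\ge4$.

The following pairs have $R>1$.

| $(n,d)$ | $(3,10)$ | $(3,11)$ | $(4,6)$ | $(4,7)$ | $(5,5)$ | $(6,4)$ | $(11,3)$ |
|---|---|---|---|---|---|---|---|
| $\nu(n,d)$ | 300 | 375 | 216 | 486 | 320 | 240 | 462 |
| $\binom{n+d}n$ | 286 | 364 | 210 | 330 | 252 | 210 | 364 |

By monotonicity, these cover every pair with $n\ge3$ required by Theorem C except seven. Those seven are covered by the following known nodal hypersurfaces.

| $(n,d)$ | Hypersurface | Nodes | $b(n,d)$ |
|---|---|---|---|
| $(3,8)$ | Endraß's octic [En] | 168 | 153 |
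| $(3,9)$ | Chmutov's nonic [Ch] | 216 | 208 |
| $(4,5)$ | Schoen's quintic $\sum_{i=0}^4x_i^5=5x_0\cdots x_4$ | 125 | 106 |
| $(5,4)$ | Goryunov's quartic $4\sum_{i=0}^5x_i^4=\bigl(\sum_{i=0}^5x_i^2\bigr)^2$ [Go] | 120 | 96 |
| $(8,3)$ | Segre's cubic $\sum_{i=0}^9x_i=\sum_{i=0}^9x_i^3=0$ | 126 | 93 |
| $(9,3)$ | $2x_0+\sum_{i=1}^{10}x_i=2x_0^3+\sum_{i=1}^{10}x_i^3=0$ (cf. [Go]) | 210 | 130 |
| $(10,3)$ | The Chebyshev cubic with $k=5$ | 252 | 176 |

The nodes of the quartic are the points with four coordinates equal to $\pm1$ and two equal to $0$. The nodes of the two cubics given by explicit equations are their points with all coordinates equal to $\pm1$.

In every row the number of nodes exceeds $b(n,d)$. Proposition 6.1 completes the proof of Theorem C. ∎
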